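# Paths stochastically maximize the range of graph-indexed random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the strong form of the Benjamini–Häggström–Mossel conjecture: the range of a uniform homomorphism from a connected bipartite graph to $\mathbb Z$ is stochastically dominated by the range for the path of the same order. We prove the same statement for integer Lipschitz functions, and for every symmetric unimodal edge weight. In all these models the range on a graph is dominated by the range on each of its spanning trees.

## 1. Introduction

Let $G=(V,E)$ be a finite connected simple graph and $\omega$ an even probability distribution on $\mathbb Z$. A map $f:V\to\mathbb Z$ has weight
$$\operatorname{wt}(f)=\prod_{uv\in E}\omega(f(u)-f(v)).$$
Fix a vertex $o$ and choose $f$ with $f(o)=0$ with probability $\operatorname{wt}(f)/Z_G$, where $Z_G$ is the normalizing constant. Put $R_G=\max f-\min f$. We consider two kinds of model.

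- In the **standard model**, $\omega(\pm1)=1/2$ and $G$ is bipartite. Then $f$ is a uniform homomorphism to $\mathbb Z$.
- In a **unimodal model**, $\omega(0)\ge\omega(1)\ge\omega(2)\ge\cdots$. Examples are uniform $m$-Lipschitz functions, the solid-on-solid model and the integer Gaussian field. Uniform $1$-Lipschitz functions form the *lazy model*.

**Previous results.** Benjamini, Häggström and Mossel [1, Conjecture 2.10] conjectured that the path $P_n$ maximizes $R_G$ in the standard model. The weak form concerns the expectation, and the strong form asserts stochastic domination. Loebl, Nešetřil and Reed [6] considered the lazy analogue.

The weak forms were proved for trees by Wu, Xu and Zhu [7], for unicyclic graphs by Bok and Nešetřil [3], and for all graphs by Zhu [8]. Berger, Ji and Metz [2] proved the strong form for trees in the lazy model and for spiders in the standard model. To my knowledge the strong form was open in both models, and in the standard model it was open even for trees.

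**New results.**

**Theorem 1.** *In the standard model and in every unimodal model, if $G$ has $n$ vertices, then*
$$\mathbb P(R_G\ge k)\le \mathbb P(R_{P_n}\ge k)\qquad\text{for all }k.$$

**Theorem 2.** *In the same models, $\mathbb P(R_G\ge k)\le\mathbb P(R_T\ge k)$ for all $k$ and every spanning tree $T$ of $G$.*

Theorem 1 settles both strong conjectures. Summing over $k$ recovers the two expectation inequalities of [8], which we do not use.

Section 2 proves Theorem 2 and the unimodal case of Theorem 1. Sections 3–5 treat trees in the standard model, where parity makes the argument longer.

Some ingredients come from earlier work. Identity (1), and the versions of Lemmas 3 and 4 for lazy trees and for spiders, are in [2]. Several of our tree transformations are variants of the KC-transformation and LS-switch used by Csikvári and Lin [5]. The proof of Theorem 2 uses the familiar Ising model of signs about a level (see [4]) and the expansion behind Griffiths' first inequality.

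## 2. Reduction to trees

Let $N_K(G)$ be the total weight of the maps $V\to[0,K]$. We call $K$ the *level*. Each translation class of maps of range at most $k$ has exactly one member that takes values in $[0,k]$ and attains $k$. Hence
$$N_k(G)-N_{k-1}(G)=Z_G\,\mathbb P(R_G\le k).\tag{1}$$

For a rooted tree $A$, let $F_A^K(x)$ be the weight of the maps $A\to[0,K]$ that send the root to $x$. Let $A\vee C$ be obtained by identifying the roots of $A$ and $C$. Let $A^+$ be obtained by joining a new root to the root of $A$. These operations generate all rooted trees from a single vertex, for which $F^K=\mathbf 1_{[0,K]}$. We have
$$F^K_{A\vee C}=F^K_AF^K_C,\qquad F^K_{A^+}=\mathbf 1_{[0,K]}\cdot(\omega*F^K_A).$$

In the standard model, call two integers *compatible* if they have the same parity. In a unimodal model, all pairs are compatible. A family $(F^K)$, indexed by consecutive levels, is *admissible* if:

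- $F^K$ vanishes outside $[0,K]$, and $F^K(x)=F^K(K-x)$;
- for compatible $x<y$, the difference $F^K(y)-F^K(x)$ is nonnegative and nondecreasing in $K$ for $K\ge x+y$.

Taking $x$ very negative shows that each $F^K(y)$ is nonnegative and nondecreasing in $K$.

**Lemma 3.** *Admissibility is preserved by products and by $F^K\mapsto\mathbf 1_{[0,K]}\cdot(\omega*F^K)$. In particular, $(F_A^K)$ is admissible for every rooted tree $A$.*

*Proof.* The family $\mathbf 1_{[0,K]}$ is admissible. For products, use
$$F(y)H(y)-F(x)H(x)=(F(y)-F(x))H(y)+F(x)(H(y)-H(x)).$$
For $H=\omega*F$ and $s=x+y$,
$$H(y)-H(x)=\sum_{z>s/2}\bigl(\omega(y-z)-\omega(x-z)\bigr)\bigl(F(z)-F(s-z)\bigr).$$
The first factor is nonnegative, and $z$, $s-z$ are compatible. So $H$ has the required monotonicity. Now apply the product formula to $H$ and $\mathbf 1_{[0,K]}$. ∎

**Proof of Theorem 2.** Let $U$ be a subtree of $T$. For $v\in U$, let $A_v$ be the component of $T-E(U)$ containing $v$, rooted at $v$. Write $F_v=F^K_{A_v}$ and set
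$$W_K(U)=\sum_{f:V\to\mathbb Z}\operatorname{wt}(f)\prod_{v\in U}F_v(f(v)),$$
where the weight is taken in $G$. Then $W_K(T)=N_K(G)$ and $W_K(\{o\})=Z_GN_K(T)$. Also $Z_T=1$. By (1), it suffices to show that $W_K(U)-W_K(U-w)$ is nondecreasing in $K$ whenever $w$ is a leaf of $U$.

Let $u$ be the neighbour of $w$ in $U$. The difference is the absolutely convergent sum
$$\sum_{f}\sum_{t\in\mathbb Z}\operatorname{wt}(f)\,\omega(t-f(u))\,\bigl[F_w(f(w))-F_w(t)\bigr]\prod_{v\in U-w}F_v(f(v)).$$
Let $D_K(s)$ be the part with $f(w)+t=s$. In the standard model only even $s$ contribute. Reflection in $K/2$ gives $D_K(s)=D_K(2K-s)$.

Fix $s$ and let $K\ge s$. Write $f(v)=s/2+\sigma_vr_v$ with $r_v\ge0$ and $\sigma_v=\pm1$, so that $t=s/2-\sigma_wr_w$. Fix $r$ and sum over all $\sigma$. This counts each $f$ a number of times that depends only on $r$. The summand has three kinds of factor.

- The weight of $uw$ times $\omega(t-f(u))$ equals $\omega(r_w-r_u)\,\omega(r_w+r_u)$, which does not depend on $\sigma$.
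- Every other edge $ab$ has weight $\alpha_++\alpha_-\sigma_a\sigma_b$, where $\alpha_\pm=\frac12[\omega(r_a-r_b)\pm\omega(r_a+r_b)]\ge0$.
- We have $F_v(f(v))=\beta_v^++\sigma_v\beta_v^-$, where $\beta_v^\pm=\frac12[F_v(s/2+r_v)\pm F_v(s/2-r_v)]$. The square bracket in the sum equals $2\sigma_w\beta_w^-$.

Every monomial in the signs has a nonnegative sum over $\sigma$. We therefore obtain $\beta^-_w$ times a polynomial in the $\beta_v^\pm$ whose coefficients are nonnegative and independent of $K$.

By Lemma 3, $D_K(s)$ is nonnegative and nondecreasing in $K\ge s$. Moreover $D_s(s)=0$, because $\beta_w^-=0$ at level $s$. Hence $\sum_sD_K(s)=2\sum_{s<K}D_K(s)$ is nondecreasing in $K$. ∎

**Lemma 4.** *Let $B$ be a tree with an automorphism exchanging two vertices $v,w$. In the standard model, assume that their distance is even. Form $T$ by attaching rooted trees $A$ and $C$ at $v$. Form $\widetilde T$ by attaching $A$ at $v$ and $C$ at $w$. Then $\mathbb P(R_T\le k)\ge\mathbb P(R_{\widetilde T}\le k)$ for all $k$.*

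*Proof.* Let $L_K(x,y)$ be the weight of the maps $B\to[0,K]$ with $v\mapsto x$ and $w\mapsto y$. It is symmetric, nondecreasing in $K$, and supported on compatible pairs. Symmetrizing in $x,y$ and reflecting in $K/2$ gives
$$N_K(T)-N_K(\widetilde T)=2\sum_{x<y,\ x+y<K}L_K(x,y)\bigl(F^K_A(y)-F^K_A(x)\bigr)\bigl(F^K_C(y)-F^K_C(x)\bigr).$$
This is nondecreasing in $K$ by Lemma 3. ∎

A tree that is not a path has a pendant path at a vertex of degree at least three. In a unimodal model, Lemma 4 lets us move another branch at that vertex to the end of the pendant path. This reduces the number of leaves. Iterating and using Theorem 2 proves **Theorem 1 for unimodal models**.

## 3. Trees in the standard model: preliminaries

From now on we count homomorphisms, that is, we replace $\omega$ by $\mathbf 1_{\{\pm1\}}$. Fix $k$. Quantities are taken at level $k$ unless stated otherwise, and **a prime always means level $k-1$**. Put
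$$\delta X=X-X',\qquad q(T)=\delta N(T),\qquad g_A=\delta F_A .$$
Thus $g_A(x)$ counts the homomorphisms $A\to[0,k]$ that send the root to $x$ and attain $k$. We write $F_{T,v}$ and $g_{T,v}$ when $T$ is rooted at $v$.

By (1) and Theorem 2, it remains to prove the following.

**Proposition 5.** *Every tree $T$ on $n$ vertices satisfies $q(T)\ge q(P_n)$.*

### 3.1. The cases $k\le3$

For $k\le1$ there is equality. If the colour classes have sizes $a,b$, then $N_1=2$ and $N_2=2^a+2^b$. This settles $k=2$.

For $k=3$ we have $N_3=2i(T)$, where $i$ counts independent sets (the preimages of $\{0,3\}$). So
$$q=2i-2^a-2^b,\qquad p_n:=q(P_n)=2\Phi_{n+2}-2^{\lfloor n/2\rfloor}-2^{\lceil n/2\rceil},$$
where $\Phi_1=\Phi_2=1,\ \Phi_3=2,\dots$ are the Fibonacci numbers.

Define $q$ by the same formula for properly two-coloured forests. The bound $q\ge p_m$ for trees of order $m$ implies it for forests of order $m$. Indeed, if both classes are nonempty we can add edges to make a tree, and otherwise $q=2^m-1$.

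We use induction. Trees of diameter at most three have the largest possible value $q=2^{n-1}$, so assume $n\ge5$ and $a,b\ge2$. Let $l$ be an end of a longest path, and let its neighbour $u$ lie in the class of size $a$.

Suppose $u$ has degree two, with other neighbour $w$. Then
$$q(T)=2q(T-l-u)+q(T-l-u-w)+2^{a-1}+2^{b-2}.$$
The path satisfies this recurrence with exponents differing by at most one. Hence $q(T)\ge p_n$.

Otherwise $u$ has a second leaf $\bar l$, and $q(T)=q(T-l)+2q(T-l-\bar l-u)+2^a$. Hence
$$q(T)-p_n\ge p_{n-1}+2p_{n-3}-p_n+2^a=2\Phi_{n-3}-2^{\lfloor n/2\rfloor}+2^a .$$
This is nonnegative unless $a=2$ and $n\in\{8,10\}$: check $n\le12$ and use $\Phi_{j+2}\ge2\Phi_j$. When $a=2$, we have $q(T)=2^{n-1}-2(2^r-1)(2^s-1)$ with $r+s=n-3$. In the two remaining cases this is at least $86>p_8=78$ and $302>p_{10}=224$.

**From now on $k\ge4$.**

### 3.2. General estimates

A rooted tree is *nontrivial* if it has an edge. Its *depth* is the greatest distance from the root. Let $\Pi_t$ be the path with $t$ edges, rooted at an end. Put $Y_0=\Pi_1\vee\Pi_1$ and $Y_{\ell+1}=Y_\ell^+$. Thus $Y_\ell$ is a stem of length $\ell$ ending in two leaves. Let $M$ be the adjacency matrix of the path $[0,K]$.

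We repeatedly use
$$g_{A\vee C}=g_AF_C+F_A'g_C,\qquad g_{A^+}(x)=g_A(x-1)+g_A(x+1)\quad(0\le x<k).\tag{2}$$
For every rooted tree,
$$F(x)\le F(y)\ \text{ and }\ g(x)\le g(y)\qquad\text{if }x\le y,\ \ x\equiv y\ (\mathrm{mod}\ 2),\ \ x+y\le k.\tag{3}$$
This follows from Lemma 3. When $x+y=k$, note that $g(y)-g(x)=F'(y-1)-F'(x-1)$. At an odd level $K$, symmetry and Lemma 3 show that $F^K$ is nondecreasing on all of $[0,(K+1)/2]$.

Since $F^K_{\Pi_1}=2-\mathbf 1_{\{0,K\}}$ on $[0,K]$, we have $q(C\vee\Pi_1)=2q(C)-2g_C(0)$. Iterating, with $g_i=g_C(i)$, gives
$$\begin{aligned}q(C\vee\Pi_2)&=4q(C)-4g_0-2g_1,& q(C\vee Y_0)&=4q(C)-6g_0,\\ q(C\vee\Pi_3)&=8q(C)-10g_0-4g_1-2g_2,& q(C\vee Y_0\vee\Pi_1)&=8q(C)-14g_0.\end{aligned}\tag{4}$$

Put $\nabla F(y)=F(y+1)-F(y-1)$. For symmetric functions $F,H$ supported on $[0,K]$, direct expansion gives
$$4\langle F,H\rangle-\langle MF,MH\rangle=4F(0)H(0)+2\sum_{0\le y<K/2}\nabla F(y)\nabla H(y).\tag{5}$$
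For admissible families, every term on the right is nonnegative and nondecreasing in $K$.

**Lemma 6.** *Consider a nontrivial rooted tree with root degree $d$.*

*(a) For $K\ge4$, $F^K(2)\ge2^dF^K(0)$, with equality if $K=4$. For $K\ge6$, depth at least two implies $F^K(3)\ge\frac43F^K(1)$, and depth at least three implies $F^K(2)\ge\frac73F^K(0)$.*

*(b) We have $g(2)\ge2^dg(0)$. If $k\ge6$, then $g(2)\ge2^{d-1}(1+\sqrt2)g(0)$ and $g(3)\ge\sqrt2\,g(1)$. If $k\ge8$, then $g(2)\ge2.6\,g(0)$.*

*Proof.* (a) For a tree $A^+$, writing $F=F_A^K$, the two ratios are
$$1+\frac{F(3)}{F(1)}\qquad\text{and}\qquad\frac{F(2)+F(4)}{F(0)+F(2)}.$$
The three bounds follow in turn from Lemma 3, taking products over the branches at the root.

(b) Let $c$ be an integer with $2\le c\le k/2$, and put $\phi(x)=\sin\frac{(x+1)\pi}{2c+2}$. We claim that every rooted tree satisfies
$$g(x)/\phi(x)\le g(x+2)/\phi(x+2)\qquad(0\le x\le c-1).$$
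For $x=c-1$ this is (3). For smaller $x$ use induction on the tree, starting from $g(x)=0$ for a single vertex. Products are covered by (2) and Lemma 3. Also $g_{A^+}(x)/\phi(x)$ is a fixed multiple of a weighted average of the ratios $g_A(x\pm1)/\phi(x\pm1)$, with only the upper one present when $x=0$. This proves the claim.

The choices $c=2,3,4$ give the bounds for $d=1$. For $k\ge5$, (2) and (a) give the rest. For $k=4$, use $F(2)=2^dF(0)$ and $F'(2)\le2^dF'(0)$. ∎

### 3.3. Paths and stems

At level $K\ge4$, put $\pi_y=M^\ell(0,y)$. Reflecting a walk after its last visit to $(y+z)/2$ gives
$$\pi_z\le\pi_y\qquad\text{if }0\le y<z,\ \ y\equiv z\ (\mathrm{mod}\ 2),\ \ y+z\ge K.\tag{6}$$
For even $\ell\ge2$ we also have $\pi_0\le\pi_2\le3\pi_0$. The first inequality comes from changing the last step. The second holds because $\|M\|\le2$, so that $\pi_0+\pi_2=M^{\ell+2}(0,0)\le4M^\ell(0,0)$.

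Call $A$ *tame* if $A=\Pi_{\ell+1}$ or $A=Y_\ell$ with $\ell\ge2$ even.

**Lemma 7.** *In (a) and (b), let $K\ge5$ be odd and $a_i=F_A^K(i)$.*

*(a) If $A=Y_\ell$ with $\ell\ge2$, then $a_0\le5(a_2-a_1)$. If $\ell$ is also even, then $a_1-2a_0\le2(a_2-a_1)$, and for $K\ge7$ also $2a_0-a_1\le a_0/5$.*

*(b) If $A$ is tame, then $2a_0-a_1\le a_2-2a_0$ for $K=5$, and $2a_0-a_1\le a_3-a_2$ for $K\ge7$.*

*(c) If $k=7$ and $A\ne\Pi_3$ is tame, then $g_A(2)\ge\frac52g_A(0)$ and $F_A(2)\ge(1+\sqrt2)F_A(0)$.*

*(d) If $k\ge8$ and $A=Y_\ell$ is tame, then $F_A(2)\ge\frac{13}5F_A(0)$.*

*Proof.* Write $F_A=M^\ell X$ with $X=F_{Y_0}$ or $X=F_{\Pi_1}$. Then $a_i=\sum_y\pi_yU_i(y)$, where
$$U_0=X,\quad U_1=MX,\quad U_2=(M^2-1)X,\quad U_3=(M^3-2M)X.$$
We list these vectors by the distance $0,1,2,3,\ge4$ from $y$ to $\{0,K\}$. The last row is for $K\ge7$.

| | $A=Y_\ell$ | $A=\Pi_{\ell+1}$ |
|---|---|---|
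| $U_0$ | $(1,4,4,4,4)$ | $(1,2,2,2,2)$ |
| $U_1$ | $(4,5,8,8,8)$ | $(2,3,4,4,4)$ |
| $U_2$ | $(4,8,9,12,12)$ | $(2,4,5,6,6)$ |
| $U_3$ | $(4,8,12,13,16)$ | $(2,4,6,7,8)$ |

The combinations we need have the following coefficients.

| | $A=Y_\ell$ | $A=\Pi_{\ell+1}$ |
|---|---|---|
| $5a_2-5a_1-a_0$ | $(-1,11,1,16,16)$ | |
| $2a_2-3a_1+2a_0$ | $(-2,9,2,8,8)$ | |
| $5a_1-9a_0$, $K\ge7$ | $(11,-11,4,4,4)$ | |
| $a_3-a_2+a_1-2a_0$, $K\ge7$ | $(2,-3,3,1,4)$ | $(0,-1,1,1,2)$ |
| $a_1+a_2-4a_0$, $K=5$ | $(4,-3,1)$ | $(0,-1,1)$ |
| $4a_3-4a_2-a_0$, $K=7$ | $(-1,-4,8,0)$ | $(-1,-2,2,2)$ |

For even $\ell$, distance $0$ occurs only at $y=0$, and distance $1$ only at $y=K-1$. Use $\pi_0\le\pi_2\le3\pi_0$ and $\pi_{K-1}\le\pi_2,\pi_4$. These show that every combination is nonnegative, except that $(4,-3,1)$ also needs $2\pi_0\ge\pi_4$ at level $5$. That inequality holds by induction, since two further steps increase $2\pi_0-\pi_4$ by $\pi_2-\pi_4\ge0$. For odd $\ell$, the first row is nonnegative because $\pi_K\le\pi_{K-2}$. This proves (a) and (b).

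(c) The first bound holds for $\Pi_3$ and $Y_2$, where $g(0)=0$. Passing from $A$ to $A^{++}$ turns $2g(2)-5g(0)$ into $g(2)-3g(0)+2(a_3-a_2)$. By induction and the last row, this is at least $(a_0-g(0))/2\ge0$.

The ratio $F(2)/F(0)$ is $5/2$ for $\Pi_5$ and $13/5$ for $Y_2$. Two steps turn a ratio $\rho$ into at least $(1+3\rho)/(1+\rho)$, which preserves $\rho\ge1+\sqrt2$.

(d) The inequalities $5F(2)\ge13F(0)$ and $13F(4)\ge16F(2)$ hold for $Y_2$. After one step they give $5F(3)\ge8F(1)$. Since $F(5)\ge F(3)$, a second step restores both. ∎

## 4. Transformations of trees

In this section $a_i=F_A(i)$ and $c_i=F_C(i)$.

### 4.1. Inserting two edges

Let $T_0=A\vee C$. Form $\widetilde T$ by joining the roots of $A$ and $C$ by a path of length two. By (5),
$$q(\widetilde T)=4q(T_0)-4g_{T_0}(0)-2\Sigma,\qquad \Sigma=\sum_{0\le y<k/2}\delta\bigl[\nabla F_A(y)\nabla F_C(y)\bigr].\tag{7}$$

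**Lemma 8.** *Let $k=5$ or $k\ge7$, and let $A,C$ have depth at least three. If $k\in\{5,7\}$, assume also that $A$ is tame and $A\ne\Pi_3$. Then*
$$\Sigma\ge2g_{T_0}(0)+\min\{g_{T_0}(1),F'_{T_0}(0)\}.$$

*Proof.* All terms of $\Sigma$ are nonnegative. The term $y=0$ is $g_{T_0}(1)$. The term $y=1$ is
$$(a_2-a_0)\bigl(g_C(2)-g_C(0)\bigr)+\bigl(g_A(2)-g_A(0)\bigr)(c_2'-c_0').$$
Compare it with $g_{T_0}(0)=a_0g_C(0)+g_A(0)c_0'$. By Lemmas 6 and 7(c), each summand exceeds its counterpart by a factor of at least two:

- for $k\ge8$, both factors are at least $\frac43\cdot1.6$;
- for $k=7$, they are at least $\sqrt2\cdot\sqrt2$ and $\frac32\cdot\frac43$;
- for $k=5$, both are at least $3$ if $C$ has root degree at least two.

It remains to treat $k=5$ and $C=D^+$. Here $a_2'=2a_0'$ and $c_2'=2c_0'$. Hence
$$\Lambda:=\Sigma-2g_{T_0}(0)-F'_{T_0}(0)=B(a)-a_1'c_1',$$
where
$$B(a)=a_1c_1+(a_2-a_0)(c_2-c_0)+(a_2-a_1)(c_2-c_1)-2a_0c_0.$$
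We show that $\Lambda\ge0$.

Put $d_i=F_D(i)$, so that $(c_0,c_1,c_2)=(d_1,\,d_0+d_2,\,d_1+d_2)$. Put $\mu=d_2-d_1+g_D(2)$. We claim that every $D$ of depth at least two satisfies
$$d_0\le2\mu,\qquad d_1\le3\mu.\tag{8}$$
First let $D=E^+$ with $E$ nontrivial, and put $e_i=F_E(i)$. Then $d_2-d_1=e_1-e_0$ and $g_D(2)\ge g_E(3)\ge e_2-e_1$, so $\mu\ge e_2-e_0$. Now (8) follows from $d_0=e_1\le e_2$, $d_1=e_0+e_2$ and $e_2\ge2e_0$. Attaching a further tree $H$ at the root multiplies $\mu$ by at least $F_H(2)$, and multiplies $d_0,d_1$ by at most $F_H(2)$. This proves (8).

Put $x=d_2-d_1$ and $\gamma=g_C(1)$. Both are nonnegative, $x+\gamma\ge\mu$, and $c_1'=c_1-\gamma$. Substitution gives:

| $A$ | $(a_0,a_1,a_2)$ | $a_1'$ | $\Lambda$ |
|---|---|---|---|
| $\Pi_5$ | $(10,19,23)$ | $18$ | $14x+18\gamma-3d_0-2d_1$ |
| $Y_2$ | $(5,12,13)$ | $12$ | $8x+12\gamma-d_0-d_1$ |
| $Y_4$ | $(18,37,43)$ | $36$ | $26x+36\gamma-5d_0-4d_1$ |
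| $Y_6$ | $(61,117,141)$ | $108$ | $89x+108\gamma-15d_0-9d_1$ |

Each value of $\Lambda$ is nonnegative by (8).

Replacing $A$ by $A^{++}$ triples $a_1'$. It therefore replaces $\Lambda$ by $3\Lambda+B(\hat a)$, where $\hat a=(M^2-3)a$. For $\Pi_5$ and $Y_6$, the vector $\hat a$ is $(3,4,6)$ and $(19,24,37)$ respectively. Both satisfy
$$0\le\hat a_0\le\hat a_1\le\hat a_2,\qquad \hat a_1+\hat a_2\ge3\hat a_0 .$$
These conditions are preserved by $M$. Since $c_2\ge c_1\ge c_0$ and $c_2\ge2c_0$, they imply $B(\hat a)\ge(\hat a_1+\hat a_2-3\hat a_0)c_0\ge0$. Induction covers all longer tame trees. ∎

### 4.2. Three exceptional families

**Lemma 9.** *Proposition 5 holds for $Y_\ell$ and for $Y_0\vee Y_\ell$, where $\ell\ge1$. If $k=5$ or $k\ge7$, it also holds for $Y_\ell\vee Y_m\vee\Pi_1$ with $\ell,m\ge2$ even.*

*Proof.* For a path rooted at an end, we first show that $g(x)\le g(x+1)$ for $0\le x\le\lfloor(k-1)/2\rfloor$. Consider the largest such $x$. At the odd one of the levels $k-1,k$, the values of $F$ at $x$ and $x+1$ agree. At the even level $2c$,
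$$2F_{\Pi_t}(c\pm1)=F_{\Pi_{t+1}}(c)\le2F_{\Pi_t}(c).$$
This gives the inequality for the largest $x$. Smaller $x$ follow from (2) by induction on $t$. By (4), the inequality $g(0)\le g(1)$ settles $Y_\ell$.

Put $\beta_t=q(\Pi_t)$, $D_t=q(Y_0\vee Y_{t-2})$ and $g_i=g_{\Pi_{t-1}}(i)$. Since $F_{Y_0}=3F_{\Pi_1}-2$ on $[0,K]$,
$$D_t=9\beta_t-12\beta_{t-1}+4\beta_{t-2}\ge8\beta_{t-1}-18g_0 .$$
By (4), $D_t-\beta_{t+2}\ge4g_1+2g_2-8g_0\ge0$. This settles the second family.

For the third family, put $t=\ell+m+2$ and $h=g_{Y_\ell\vee Y_m}(0)$. Then $q(T)=2D_t-2h$. By (7) and Lemma 8, $D_{t+2}\le4D_t-8h$. So $4q(T)\ge4D_t+D_{t+2}$. Adding leaves one at a time also gives
$$D_{t+2}=4\beta_{t+2}-10(g_0+g_2)+4g_1,\qquad\beta_{t+3}=2\beta_{t+2}-4g_1-2g_3 .$$
Therefore
$$4\bigl(q(T)-\beta_{t+3}\bigr)\ge36g_1+8g_3-2g_2-42g_0\ge6(g_2-g_0)\ge0.\qquad∎$$

### 4.3. Moving a branch

**Lemma 10.** *Let $T=A\vee C\vee E$ with root $v$, where $A,C$ are nontrivial. Let $u$ be the vertex of $E$ at distance $\ell$ from $v$. None of the following moves increases $q$.*

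*(M1) Let $E=\Pi_{\ell+1}$ with $\ell\ge2$ even. Assume that $k$ is even, or $\ell=2$, or $A$ is tame. Move $C$ to $u$.*

*(M2) Let $E=Y_\ell$ and $A=Y_m$ with $\ell,m\ge2$ even. Assume that $k=5$ or $k\ge7$, and that $C$ has depth at least three or root degree at least two. Move $C$ to $u$, and move one leaf of $E$ from $u$ to $v$.*

*(M3) Let $E=Y_\ell$ with $\ell\ge3$ odd. Move $C$ to a leaf adjacent to $u$, under either of these assumptions:*

- *$k\ge8$ is even and $A=Y_m$ with $m\ge2$;*
- *$k$ is odd, $A$ has depth at least two, and $c_2/c_1\le a_2/a_1$.*

*Proof.* Let $\Delta$ be half the decrease in $N$. We must show that $\delta\Delta\ge0$. Put $P=M^\ell$. Sums over pairs are over $0\le x<y$ of equal parity with $x+y<K$.

**(M1) and (M2).** Put $\varepsilon=1$ in (M1) and $\varepsilon=2$ in (M2). Symmetrizing as in Lemma 4 gives, at level $K$,
$$\Delta=2\varepsilon\sum_{1\le x<y}P(x,y)\bigl(F_A(y)-F_A(x)\bigr)\bigl(F_C(y)-F_C(x)\bigr)+\sum_{\substack{2\le y<K\\ y\text{ even}}}P(0,y)\,\alpha_y\gamma_y,$$
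where $\alpha_y=F_A(y)-2a_0$ and $\gamma_y=F_C(y)-\varepsilon c_0$.

Each term of the first sum has $\delta\ge0$. For $y\le k-2$, the numbers $\alpha_y,\gamma_y,\delta\alpha_y,\delta\gamma_y$ are nonnegative by (3) and Lemma 6. For $y\le k-3$, so are $\alpha_y',\gamma_y'$. Only the last term of the second sum needs attention.

*Even $k$, the term $y=k-2$.* Its increment is nonnegative unless $\alpha'_y=a_1'-2a_0'$ and $\gamma'_y=c_1'-\varepsilon c_0'$ are both negative. Since $c_1'\ge c_0'$, this can happen only in (M2), where $k\ge8$. In that case Lemmas 6(a) and 7(a),(d) give
$$\alpha_y'\gamma_y'\le\tfrac15a_0'c_0'\le\tfrac35a_0\cdot\tfrac13c_0\le\alpha_y\gamma_y .$$

*Odd $k$, the term $y=k-1$.* This term occurs only at level $k$. It equals $P(0,k-1)(a_1-2a_0)(c_1-\varepsilon c_0)$ and vanishes if $\ell=2$. So assume that $A$ is tame. The term can be negative in two ways.

First suppose $a_1<2a_0$ and $c_1>\varepsilon c_0$. The term $y=k-3$ has increment at least $P(0,k-3)\,\gamma_{k-3}\,\delta\alpha_{k-3}$. Here $P(0,k-3)\ge P(0,k-1)$ by (6), and $\gamma_{k-3}\ge\gamma_{k-1}$. Also $\delta\alpha_{k-3}$ equals $a_2-2a_0$ if $k=5$, and equals $a_3-a_2+g_A(2)-2g_A(0)$ if $k\ge7$. By Lemma 7(b) it is at least $2a_0-a_1$. So this increment covers the loss.

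Now suppose $a_1>2a_0$ and $c_1<\varepsilon c_0$, which forces (M2). The pair $(1,k-2)$ occurs only at level $k$ and contributes $4P(1,k-2)(a_2-a_1)(c_2-c_1)$. This covers the loss by Lemma 7(a), because $c_2\ge2c_0$ and $P(1,k-2)\ge M^{\ell-1}(1,k-1)=P(0,k-1)$.

**(M3).** Put $S=M^{\ell+1}$. The number of maps of $E$ that send $v$ to $x$ and the chosen leaf to $y$ is
$$2S(x,y)-P(x,0)\mathbf 1_{y=1}-P(x,K)\mathbf 1_{y=K-1}.$$
Using $S(1,y)=2P(0,y)+M^{\ell-1}(3,y)$, we obtain
$$\begin{aligned}\Delta={}&2\sum_{x<y,\ x\ne1}S(x,y)\bigl(F_A(y)-F_A(x)\bigr)\bigl(F_C(y)-F_C(x)\bigr)\\&+\sum_{\substack{3\le y\le K-2\\ y\text{ odd}}}\Bigl[2M^{\ell-1}(3,y)\bigl(F_A(y)-a_1\bigr)+P(0,y)\bigl(3F_A(y)-4a_1\bigr)\Bigr]\bigl(F_C(y)-c_1\bigr)\\&+P(0,K)\,a_0(c_1-c_0).\end{aligned}$$
Each term in the first line has $\delta\ge0$. So does each term in the second line with $y\le k-3$. Indeed, by Lemma 6, $X=3F_A(y)-4a_1$ satisfies $X\ge0$ and $\delta X\ge0$, and $\delta(XZ)=X\,\delta Z+Z'\,\delta X$.

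*Even $k$.* The only loss is $P'(0,k-1)\,a_0'(c_1'-c_0')$. The pair $(0,k-2)$ has increment at least
$$2S'(0,k-2)\bigl(g_A(k-2)-g_A(0)\bigr)(c_1'-c_0').$$
Expanding the last two steps and using (6) gives $S'(0,k-2)\ge3P'(0,k-1)$. By Lemma 7(a), $g_A(k-2)-g_A(0)\ge a_2'-a_1'\ge a_0'/5$. So this increment covers the loss.

*Odd $k$.* The only possible loss is $P(0,k-2)(4a_1-3a_2)(c_2-c_1)$. It is positive only if $a_2/a_1=1+t$ with $0\le t<1/3$. In that case
$$(4a_1-3a_2)(c_2-c_1)\le t(1-3t)a_1c_1\le\tfrac1{12}a_1c_1.$$
Also $a_0\le a_2/2\le\frac23a_1$, and likewise $c_0\le\frac23c_1$. The pair $(0,k-1)$ occurs only at level $k$ and contributes
$$2S(0,k-1)(a_1-a_0)(c_1-c_0)\ge\tfrac29P(0,k-2)\,a_1c_1,$$
which covers the loss. ∎

For odd $k$, (M3) applies after possibly exchanging the names $A$ and $C$, provided one of them has depth at least two. This is because a tree of depth one has the smallest possible ratio $F(2)/F(1)=1$.

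### 4.4. Two facts for even $k$

**Lemma 11.** *Let $k=2c$.*

*(a) If every childless vertex of a rooted tree has odd distance from the root, then $g(0)\le g(1)$.*

*(b) Form $T$ by joining the roots of $A$ and $C$ by a path of odd length $\ell$ and adding a leaf at each root. Form $\widetilde T$ by joining the roots by a path of length $\ell+2$. Then $q(T)\ge q(\widetilde T)$.*

*Proof.* (a) Call $x\in[0,k]$ *suitable* for a rooted tree if sending the root to $x$ forces all childless vertices to odd heights. For suitable $x$,
$$2F(x)\le F(x-1)+F(x+1).$$
This holds for a single vertex. It passes from $A$ to $A^+$ by addition. It passes to products by Chebyshev's sum inequality, since the values at $x-1$ and $x+1$ are ordered in the same way for all rooted trees. With (3), it gives $F(x)\le F(x+1)$ for suitable $x\le c$.

We claim that $g(x)\le g(x+1)$ for suitable $x\le c$. For $x=c$, this follows from $F'(c+1)\le F'(c)$. For $x<c$, it follows from (2) by induction on the tree, since $F'(x)\le F'(x+1)$. Now take $x=0$.

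(b) Put $D=\operatorname{diag}(F_{\Pi_1})$, $S=M^{\ell+1}$ and $X=DM^\ell D-M^{\ell+2}$. We need $\delta\langle F_A,XF_C\rangle\ge0$.

Let $\chi$ be a symmetric function on $[0,K]$ that is constant on each parity class. Let $\chi^*$ be $\chi$ with its two values exchanged. Then $D\chi=M\chi^*$ and $M\chi=D\chi^*$. So, for symmetric $F$,
$$\langle\chi,XF\rangle=\langle\chi^*,(SD-DS)F\rangle=\chi(1)L(F),\qquad L(F):=2\sum_yS(0,y)\bigl(F(y)-F(0)\bigr).$$
Note that $L(\chi)=0$.

At level $k-1$, let $\chi_A$ be the constant $a_0'$. At level $k$, let it equal $a_0$ at even points and $a_0'$ at odd points. The two-level family $\bar F_A=F_A-\chi_A$ is admissible. Indeed, differences within a parity class of $[0,K]$ are unchanged, and $0\le\bar F_A'\le\bar F_A$ by (3) and monotonicity at odd levels. Define $\bar F_C$ in the same way.

Both new families vanish at $0$ and $K$. Hence, at both levels,
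$$\langle F_A,XF_C\rangle=a_0'L(F_C)+c_0'L(F_A)+\langle M^\ell\bar F_A,(4-M^2)\bar F_C\rangle .$$
Each term has $\delta\ge0$, by Lemma 3 and (5). ∎

## 5. Proof of Proposition 5 for $k\ge4$

A *junction* is a vertex of degree at least three. A *fork* is a vertex of degree three adjacent to two leaves. A *branch* at $v$ is a component of $T-v$ together with $v$, rooted at $v$.

Among trees on $n$ vertices, choose $T$ to minimize the following quantities, in this order:

1. $q$;
2. the number of leaves;
3. the number of leaves whose neighbour has degree two;
4. the number of forks.

Suppose that $T$ is not a path. Then $T$ is none of the trees covered by Lemma 9. It also has the following two properties.

**(I)** *No junction has a branch $Y_1$ or a branch $\Pi_t$ with $t$ even. No vertex is adjacent to three leaves.*

In the first two cases, Lemma 4 reduces the number of leaves without increasing $q$. In the last case, replace three leaves by $\Pi_3$ and use (4) with $g(2)\ge2g(0)$.

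Consequently, each branch at a junction is $\Pi_1$ or has depth at least three.

**(II)** *No junction has a branch $\Pi_3$. If $k$ is even, no junction has a branch $\Pi_t$ with $t\ge2$.*

Otherwise $t$ is odd by (I). Since $T\ne Y_t$, we can split the other branches as $A\vee C$ with $A\ne\Pi_1$. Then (M1) preserves the number of leaves and reduces the third quantity.

### 5.1. The cases $k=5$ and $k\ge7$

Call a branch *long* if it is $\Pi_t$ with $t\ge3$ or $Y_\ell$ with $\ell\ge2$.

If $k$ is odd, every long branch at a junction is tame. Indeed, if $Y_\ell$ were a branch with $\ell$ odd, then (M3) would apply, since $T\ne Y_0\vee Y_\ell$. It would reduce the number of leaves.

**No junction has two long branches.** Suppose one does, and let $C$ consist of its remaining branches.

- If one of the two is a path, then $k$ is odd by (II). The other is then tame, and (M1) reduces the third quantity.
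- If both are of the form $Y_\ell$ and one has odd $\ell$, then $k$ is even. Now (M3) reduces the number of leaves.
- If both are of the form $Y_\ell$ with even $\ell$, then $C\ne\Pi_1$ by Lemma 9. Now (M2) preserves the second and third quantities and reduces the number of forks.

Each case contradicts the choice of $T$.

Call a junction *good* if it has a leaf, a long branch, and another branch of depth at least three.

**There is at most one good junction.** Suppose $u\ne v$ are good. Delete one leaf at each to obtain $T_0$. Label them so that $g_{T_0,u}(0)\le g_{T_0,v}(0)$.

Write $T_0=A\vee C$ with root $v$, where $A$ is the long branch at $v$. A good junction is not a fork, so $C$ contains $u$ and its long branch. Hence $C$ has depth at least three, and Lemma 8 applies.

Let $J$ count the maps $T_0\to[0,k-1]$ with $v\mapsto0$ and $u\mapsto k-1$. Clearly $J\le F'_{T_0,v}(0)$. Translating by one gives $J\le g_{T_0,v}(1)$. Expanding the factors $2-\mathbf 1_{\{0,K\}}$ of the two deleted leaves gives
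$$q(T)\ge4q(T_0)-4g_{T_0,u}(0)-4g_{T_0,v}(0)-2J .$$
The tree $\widetilde T$ of (7) has $n$ vertices and fewer leaves than $T$. By Lemma 8,
$$q(T)-q(\widetilde T)\ge2\bigl(\Sigma-2g_{T_0,v}(0)-J\bigr)\ge0,$$
a contradiction.

**Conclusion.** Some junction is not a fork, since $T$ is neither $Y_\ell$ nor $Y_0\vee Y_\ell$. Let $r$ be the good junction if there is one, and otherwise any junction that is not a fork. Among the junctions that are not forks, let $v$ be farthest from $r$.

Every branch at $v$ leading away from $r$ is a single leaf or is long. There are at most two leaves and at most one long branch. If $v=r$, this makes $v$ a fork. If $v\ne r$, then, since $v$ is not a fork, these branches include both a leaf and a long branch. The branch towards $r$ has depth at least three, so $v$ is a good junction different from $r$. Both cases are impossible.

### 5.2. The cases $k=4$ and $k=6$

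By (II), every leaf is adjacent to a junction. By (I), $T$ is not a star. So the subtree spanned by the junctions has at least two ends, and each end is a fork.

Both colour classes contain leaves. Otherwise Lemma 11(a) and (4) let us replace the two leaves at a fork by $\Pi_2$ without increasing $q$.

If there were only two forks, all junctions would lie on one path and each would have a leaf. Two consecutive junctions would then be at odd distance, and Lemma 11(b) would reduce the number of leaves.

So there are at least three forks. Choose two, $u$ and $\bar u$, in the same colour class, with $g_{T,\bar u}(0)\le g_{T,u}(0)$. Write $T=C\vee Y_0$ with root $u$, and put
$$h_i=g_C(i),\qquad\Gamma=h_2+2h_1-h_0,\qquad T^*=C\vee\Pi_3 .$$
Then $h_0=g_{T,u}(0)$, and $q(T^*)=2q(T)-2\Gamma$ by (4).

Let $w$ be any junction of $T^*$ that has a leaf. Deleting that leaf gives a tree on $n$ vertices with fewer leaves than $T$ and with $q=q(T)-\Gamma+g_{T^*,w}(0)$. By the choice of $T$,
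$$\Gamma<g_{T^*,w}(0).\tag{9}$$
We apply this to two choices of $w$.

**First choice: $w=\bar u$.** Let $L(y)$ count the maps of $C$ with $\bar u\mapsto0$ and $u\mapsto y$. Only even $y$ occur. The function $F_{\Pi_3}-2F_{Y_0}$ is the sum of $(1,-2,-1,0,\dots,0)$ and its mirror image. Therefore
$$g_{T^*,\bar u}(0)-2g_{T,\bar u}(0)=\delta L(0)-\delta L(2)+L(k)-L(k-2)+2L'(k-2).$$
Since $u$ is a leaf of $C$, changing its value shows that $\delta L(0)\le\delta L(2)$ and $L(k)\le L(k-2)$.

Take a map counted by $L'(k-2)$, reflect it in $(k-1)/2$, and raise one or both leaves at $\bar u$ to $k$. This shows that $3L'(k-2)\le h_1$. So (9) gives $\Gamma<2h_0+\frac23h_1$.

By (I), $C=H^{++}$ for some rooted tree $H$. The tree $H$ has depth at least two, since $T$ has three forks. Put $g_i=g_H(i)$ and $b_i=F_H'(i)$. Using (2), the inequality just obtained becomes the last statement in
$$h_1=2g_1+g_3,\qquad \Gamma=g_2+g_4+2h_1,\qquad g_4-g_2+\tfrac43h_1<2g_0.\tag{10}$$

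**Second choice: $w$ in the colour class opposite to $u$.** Such a junction with a leaf exists because both classes contain leaves. Put
$$Q=\sum_{x\text{ even}}g_{T^*,w}(x).$$
Use Lemma 6(b) with $d\ge3$, together with (3). This gives $Q\ge10\,g_{T^*,w}(0)$ for $k=4$, and $Q\ge(10+8\sqrt2)\,g_{T^*,w}(0)$ for $k=6$. By (9),
$$Q>10\Gamma\quad(k=4),\qquad Q>21\Gamma\quad(k=6).\tag{11}$$
On the other hand, $T^*=H\vee\Pi_5$, and so
$$Q=\delta\sum_{x\text{ odd}}F_H(x)F_{\Pi_5}(x).$$
We use this expression to contradict (11).

**The case $k=4$.** Here $g_4=g_0+b_0$ and $g_3=g_1+b_1-b_0$. So (10) gives $\Gamma>2b_0+\frac{10}3h_1$. We have $F_{\Pi_5}=(9,18,18,18,9)$ and $F'_{\Pi_5}=(8,13,13,8)$. Hence
$$Q=36g_1+23b_1-8b_0\le23h_1+15b_0\le10\Gamma,$$
contradicting (11).

**The case $k=6$.** Put $s=b_2-b_1=g_4-g_2\ge0$. If $g_2\ge\rho g_0$ with $\rho>0$, then (10) gives
$$\Gamma>(\rho+1)s+\left(\tfrac43\rho+2\right)h_1.\tag{12}$$
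We have $F_{\Pi_5}=(10,20,24,28,24,20,10)$ and $F'_{\Pi_5}=(10,19,23,23,19,10)$. Hence
$$Q=40g_1+28g_3+21b_1+5b_2-10b_0\le28h_1+21b_1+5b_2-10b_0 .$$

Suppose first that $H=E^+$. Then $E$ is nontrivial. With $e_i=F'_E(i)$, we have $(b_0,b_1,b_2)=(e_1,\,e_0+e_2,\,e_1+e_2)$. Also $s=e_1-e_0$ and $g_3\ge g_E(4)\ge e_2-e_1$. Since $e_2\ge2e_0$, it follows that
$$e_0+e_2\le3(s+g_3),\qquad b_2\le4(s+g_3).\tag{13}$$
Thus $21b_1+5b_2-10b_0=21(e_0+e_2)+5(e_2-e_1)\le63s+68g_3$. By Lemma 6(b) we may take $\rho=2.4$ in (12), and then
$$Q\le63s+96h_1\le21(3.4s+5.2h_1)\le21\Gamma .$$

Now suppose that $H$ has root degree at least two. One of its branches has depth at least two and so satisfies the second inequality in (13). Attaching a tree $B$ at the root multiplies $b_2$ by $F_B'(2)$, and multiplies $s$ and $g_3$ by at least that factor. So $b_2\le4(s+g_3)$ also holds for $H$. By Lemma 6(b) we may take $\rho=4.8$, and then
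$$Q\le28h_1+26b_2\le104s+132h_1\le21(5.8s+8.4h_1)\le21\Gamma .$$
Both cases contradict (11).

The minimizing tree is therefore a path for every $k\ge4$. Together with Section 3.1, this proves Proposition 5. With Theorem 2, it completes the proof of **Theorem 1**. ∎
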